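\documentclass[runningheads]{llncs}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,algorithm,algpseudocode}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathrm{OPT}}

\begin{document}

\title{Auction Design for Interdependent Agents with Private Valuations and Matroid Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Auction Design for Private Interdependent Valuations}
\institute{}
\maketitle

\begin{abstract}
We design welfare-maximizing auctions for agents whose values depend on the signals of all agents, when both the signals and the valuation functions are private. For valuations that are submodular over signals (SOS), constant approximations were known for a single item and for identical items sold to unit-demand agents, and the case of a general matroid was left open. We resolve it. For every matroid, and indeed every polymatroid, we give a truthful mechanism with approximation ratio $\frac{3-\sqrt5}{2}\approx 0.382$. Already for a single item, this improves on the ratio $1/5$ for private valuations and on the ratio of about $0.302$ for public valuations. For $d$-self-bounding valuations our ratio exceeds $\frac1{d+2}$, while no truthful mechanism beats $\frac1{d+1}$. We also obtain constant ratios in two multi-parameter environments: additive agents under a polymatroid constraint, and multi-unit auctions with arbitrary values for quantities. The mechanisms use random sampling, as Lu, Xu and Zhang did for value maximizers. We price each agent by a greedy run on a randomly sampled market that she cannot influence, and prove that this run is approximately monotone.

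\keywords{Auction Design \and Interdependent Values \and Private Valuations \and Matroids \and Random Sampling.}
\end{abstract}

\section{Introduction}

An auctioneer facing $n$ agents chooses an allocation and payments from their reports. Most of auction theory assumes that each agent knows what the allocation is worth to her. This fails for drilling rights, artworks and advertising slots, where one agent's information changes the value of another. The interdependent values model~\cite{MW82} describes such markets. Agent $i$ holds a signal $s_i$, and her value $v_i(s)$ is a function of the whole profile $s=(s_1,\dots,s_n)$.

An agent can now hurt her competitors by understating her signal, and without assumptions on the valuations no truthful mechanism achieves a constant fraction of the optimal welfare. Eden, Feldman, Fiat, Goldner and Karlin~\cite{EFFGK19} identified a natural assumption that suffices: \emph{submodularity over signals} (SOS), which says that a signal matters less when the other signals are high. They obtained the ratio $1/4$ in every downward-closed single-parameter environment.

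\paragraph{Private Valuations.}
That result requires the auctioneer to know the functions $v_i(\cdot)$. The way an agent evaluates information is hardly more observable than the information itself, so Eden, Goldner and Zheng~\cite{EGZ22} made the functions private too. The mechanism of~\cite{EFFGK19} then breaks down. It evaluates $v_i$ at a profile in which some signals are erased, and an agent can report any value she likes at such a profile.

For a single item and private SOS valuations, the ratio was raised from $\Omega(1/\log^2 n)$~\cite{EGZ22} to $1/5.55$~\cite{EFGMM23} and then to $1/5$~\cite{EFMM24}. The second of these papers also handles identical items and unit-demand agents. The third handles all matroids, but only for \emph{$d$-critical} valuations, where at most $d$ signals can lower a given value. An SOS valuation as simple as the average of the signals is $d$-critical only for $d$ of order $n$. This leaves the following question.

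\begin{quote}
\emph{Is there a truthful constant approximation for private SOS valuations under an arbitrary matroid constraint? Is there one when agents have multi-parameter preferences?}
\end{quote}

We answer the first question affirmatively in full, and the second in two environments.

\subsection{Our Results}

\paragraph{Problem Formulation.}
The signal of agent $i$ lies in an arbitrary set $S_i$. A \emph{value function} of agent $k$ is a map $v:S_1\times\dots\times S_n\to\R_{\ge0}$. Following~\cite{EFGMM23}, for $i\ne k$ we define its \emph{shadow} $v^{(i)}(s)=\inf_{o\in S_i}v(o,s_{-i})$, and we call $v$ \emph{$d$-self-bounding} if
\[
\sum_{i\ne k}\bigl(v(s)-v^{(i)}(s)\bigr)\le d\cdot v(s)\qquad\text{for all } s .
\]
All true and reported value functions are $d$-self-bounding, for a known $d\ge1$.

The main case is $d=1$. Suppose that $0\in S_i\subseteq\R_{\ge0}$ for all $i$. A function $v$ is \emph{SOS} if it is non-decreasing and the gain from raising one signal is non-increasing in the other signals. Then $v(s)-v^{(i)}(s)$ is at most $v(s_1,\dots,s_i,0,\dots,0)-v(s_1,\dots,s_{i-1},0,\dots,0)$, and these terms sum to at most $v(s)$. So SOS functions are $1$-self-bounding, as observed in~\cite{EFGMM23}.

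In a \emph{single-parameter} environment, agent $i$ has one value function $v_i$. She gets utility $v_i(s)x_i-p_i$ from an allocation $x_i$ and a payment $p_i$. The allocation vector must lie in a public polymatroid
\[
P=\{x\in\R_{\ge0}^n : x(T)\le f(T)\ \ \forall T\subseteq[n]\},
\]
where $f$ is monotone and submodular, $f(\emptyset)=0$, and $x(T)=\sum_{i\in T}x_i$. If $f$ is the rank function of a matroid, every $x\in P$ is the marginal vector of a lottery over independent sets~\cite{Edm70}. Multi-parameter environments are defined in Section~\ref{sec:multi}.

Each agent reports her signal and her value functions. A mechanism is \emph{truthful} if, whenever the others report truthfully, a truthful report maximizes her expected utility and makes it non-negative. The expectation is over the mechanism's coins only. This is the notion of ex-post incentive compatibility used in~\cite{EGZ22,EFGMM23,EFMM24}. The \emph{approximation ratio} is the worst-case ratio of the expected welfare to the maximum feasible welfare $\opt$.

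Once a report profile is fixed, we abbreviate $v_k=v_k(s)$ and write $v_k^{(i)}(s)=(1-\delta_{ki})v_k$, with $\delta_{ki}=0$ if $v_k=0$. Thus
\begin{equation}\label{eq:self}
\delta_{ki}\in[0,1]\qquad\text{and}\qquad\sum_{i\ne k}\delta_{ki}\le d\quad\text{for every } k .
\end{equation}

\begin{table}[tb]
\centering
\caption{Approximation ratios for SOS valuations. The middle columns give the best bounds known to us, and a dash means that we know of no constant. The last two rows make no separability assumption.}\label{tab:results}
\begin{tabular}{lccc}
\hline
Environment & \ Public valuations\ \ & \ Private valuations\ \ & This paper (private)\\ \hline
Single item & $\approx0.302$~\cite{LSZ22} & $1/5$~\cite{EFMM24} & $\frac{3-\sqrt5}{2}\approx0.382$ (Theorem~\ref{thm:single})\\
Matroid & $1/4$~\cite{EFFGK19} & -- & $\frac{3-\sqrt5}{2}\approx0.382$ (Theorem~\ref{thm:main})\\
Additive agents, polymatroid & -- & -- & $3/35$ (Theorem~\ref{thm:additive})\\
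Multi-unit, arbitrary values & -- & -- & $1/12$ (Theorem~\ref{thm:units})\\ \hline
\end{tabular}
\end{table}

Table~\ref{tab:results} lists the results. The main one is a truthful mechanism for every polymatroid with ratio
\[
\rho_d=\frac{2}{d+2+\sqrt{d^2+4d}}>\frac1{d+2}.
\]
For SOS valuations this is $\rho_1=\frac{3-\sqrt5}{2}$. No truthful mechanism exceeds $1/2$ for SOS valuations~\cite{EFFGK19}, or $\frac1{d+1}$ for $d$-self-bounding ones (Remark~\ref{rem:upper}). Hence the optimal value of the inverse ratio is determined to within an additive one, for every integer $d$. For matroids, the mechanism can be run in expected polynomial time with exact truthfulness and an arbitrarily small loss in the ratio.

\paragraph{Techniques.}
We take the use of random sampling from the auction of Lu, Xu and Zhang~\cite{LXZ23} for unit-demand value maximizers. They set prices by running a greedy algorithm on a random sample of agents, a market that the buyers cannot influence. Their key lemma compares this run with the run on the whole market in two directions: no sampled agent loses too much, and no item earns too much. They secure both properties by clipping the supply.

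We use one auxiliary market for each agent. The market of agent $i$ contains a random sample of her competitors, evaluated with her signal erased. Lemma~\ref{lem:mono} resembles their two-sided comparison. No agent does worse in her own market than in the common one, and together the agents overuse no constraint by more than a constant factor. Clipping the supply by that factor restores feasibility.

Sampling alone does not give the second property. Suppose that each value is the average of the other agents' signals and that all signals are equal. Then every sampled agent is the strict maximum of her own market. We therefore also multiply each sampled value by an independent uniform \emph{discount}. Given that agent $i$ ranks below agent $k$, she is unlikely to rank only just below. Erasing $s_i$ then lets her overtake $k$ with probability at most $\delta_{ki}$, and by~\eqref{eq:self} these probabilities have a bounded sum.

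\subsection{Related Works}

The closest works are~\cite{EFGMM23,EFMM24}. From them we take shadow values, the self-bounding condition, and the scheme of choosing candidates against shadow values and then scaling down. The first controls the number of candidates by rounding all values to a common random grid. The second uses an eating process for SOS valuations and a matroid partition argument for $d$-critical ones, where it attains the optimal ratio $\frac1{d+1}$. Independent discounts replace these devices here.

For public SOS valuations, Amer and Talgam-Cohen~\cite{AT21} obtained the optimal ratio $1/2$ for binary signals. Lu, Sun and Zhou~\cite{LSZ22} improved the single-item ratio for general signals from $1/4$ to about $1/3.315$. The multi-parameter results of~\cite{EFFGK19} for general signals assume that each value separates into a term in the agent's own signal and a term in the other signals. Earlier work on interdependent values mostly relies on single-crossing conditions; see, e.g.,~\cite{DM00,RT16}.

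Greedy prices computed from a sample are standard in online allocation~\cite{KP09,DKLRS24}, and our conditioning on the position of one agent is in the spirit of the analyses there. Random sampling is also combined with an approximate monotonicity property in~\cite{ACGH20}, for matching without money. Our multi-unit mechanism uses the decomposition method of Lavi and Swamy~\cite{LS11}. The use of Bernoulli factories to remove sampling error from a mechanism is due to Dughmi, Hartline, Kleinberg and Niazadeh~\cite{DHKN21}.

\subsection{Paper Organization}

Section~\ref{sec:single} presents the argument for one item. Section~\ref{sec:poly} proves the main theorem for polymatroids. Section~\ref{sec:multi} treats multi-parameter agents. Appendix~\ref{app:time} gives the polynomial-time implementation for matroids.

\section{Warm-up: Single Item Auction}\label{sec:single}

Fix a sampling rate $\kappa\in(0,1]$. Each agent $k$ is \emph{sampled} independently with probability $\kappa$. A sampled agent gets a discount $\xi_k$ drawn uniformly from $(0,1]$, and an unsampled agent gets $\xi_k=0$. We write $z_k=\xi_kv_k$. Almost surely, the positive $z_k$ are distinct. In this section and the next we take
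\begin{equation}\label{eq:kappa}
\kappa=\frac{1+r}{4}\in\Bigl(\frac12,1\Bigr),\qquad\text{where } r=\sqrt{1+4/d}.
\end{equation}
Since $d=4/(r^2-1)$, we have $1+\kappa d=\frac r{r-1}$ and $1-\frac1{4\kappa}=\frac r{r+1}$. Therefore
\begin{equation}\label{eq:rho}
\frac{1-\frac1{4\kappa}}{1+\kappa d}=\frac{r-1}{r+1}=\rho_d .
\end{equation}

Two observations are used throughout the paper. The first gives truthfulness.

\begin{lemma}\label{lem:menu}
Suppose that, for each realization of the discounts, agent $i$ faces a menu of allocation--payment pairs that depends on the reports only through the shadows $v^{(i)}$ of the other agents' value functions. Suppose that the menu contains the option of getting and paying nothing, and that a utility-maximizing option is selected for her according to her reported functions at the reported signals. If her actual expected allocation and payment are a fixed constant times those of the selected option, then the mechanism is truthful.
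\end{lemma}

\begin{proof}
The shadows do not depend on the report of agent $i$, so neither does her menu. If all agents are truthful, her option is selected according to her true values. It is then a best option for her, and it has non-negative utility. Taking expectations and multiplying by a constant preserve both properties. \qed
\end{proof}

The second says that a loser is rarely a narrow loser.

\begin{lemma}\label{lem:cross}
For all fixed $z>0$ and $\delta\in[0,1]$,
\[
\Pr\bigl[(1-\delta)z<z_i<z\bigr]\le\kappa\delta\cdot\Pr[z_i<z].
\]
\end{lemma}

\begin{proof}
The left side is zero if $v_i=0$. Otherwise let $b=\min\{1,z/v_i\}$. The event on the left requires $(1-\delta)b<\xi_i\le b$, so it has probability at most $\kappa\delta b$. On the right, $\Pr[z_i<z]=1-\kappa+\kappa b\ge b$. \qed
\end{proof}

The mechanism is Algorithm~\ref{alg:single}. The discounts only serve to define probabilities, and the item is then allocated by a separate lottery.

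\begin{algorithm}[tb]
\caption{\; Single Item Auction}\label{alg:single}
\begin{algorithmic}[1]
\Require The reported signals and value functions.
\Ensure Winning probabilities and expected payments.
\For{each agent $i$}
\State For discounts $\xi$, let $\theta_i=\max_{k\ne i}\xi_kv_k^{(i)}$. Call $i$ a \emph{candidate} if $z_i>\theta_i$.
\State Let $\pi_i=\theta_i/\xi_i$ if $i$ is a candidate, and $\pi_i=0$ otherwise.
\State $x_i\gets\Pr[i\text{ is a candidate}]/(1+\kappa d)$ and $p_i\gets\E[\pi_i]/(1+\kappa d)$. \Comment{Supply Clipping}
\EndFor
\State \Return $x$ and $p$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:single}
Algorithm~\ref{alg:single} is feasible and truthful, and its approximation ratio is at least $\rho_d$.
\end{theorem}

\begin{proof}
Call $k$ the \emph{leader} if $z_k$ is positive and larger than every other $z_j$. The leader is a candidate, because shadows are at most the values.

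We start with feasibility. If $k$ is the leader and $i\ne k$ is a candidate, then $(1-\delta_{ki})z_k<z_i<z_k$. Fix $i\ne k$ and all discounts other than $\xi_i$. Either $k$ cannot be the leader, or $k$ is the leader exactly when $z_i<z_k$. Lemma~\ref{lem:cross} therefore gives
\[
\Pr[k\text{ is the leader and } i\text{ is a candidate}]\le\kappa\delta_{ki}\Pr[k\text{ is the leader}].
\]
Almost surely there is a leader whenever there is a candidate. Summing over $i$ and $k$ and using~\eqref{eq:self}, the expected number of candidates is at most $1+\kappa d$. Hence $\sum_ix_i\le1$.

For truthfulness, a sampled agent is offered the item at the price $\theta_i/\xi_i$ and an unsampled agent is offered nothing. So Lemma~\ref{lem:menu} applies.

It remains to bound the welfare. Let agent $1$ have the largest value, and assume $v_1>0$. Condition on $\max_{k\ne1}z_k=qv_1$, where $q\in[0,1]$. Agent $1$ is the leader with probability $\kappa(1-q)$. Otherwise, if $q>0$, the leader is another agent with value at least $qv_1$. The expected value of the leader is thus at least
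\[
v_1\bigl(\kappa(1-q)+(1-\kappa(1-q))q\bigr)=v_1\bigl(q+\kappa(1-q)^2\bigr)\ge\Bigl(1-\frac1{4\kappa}\Bigr)v_1 .
\]
Dividing by $1+\kappa d$ and applying~\eqref{eq:rho} finishes the proof. \qed
\end{proof}

\begin{remark}\label{rem:upper}
The following standard example (see~\cite{EFMM24}) shows that no truthful mechanism has ratio $\rho>\frac1{d+1}$ for an integer $d$. Take $d+1$ agents with signals in $\{0,1\}$ and $v_i=(1+s_i)\prod_{j\ne i}s_j$. When $s_i$ is the only zero signal, only agent $i$ has a positive value, so she wins with probability at least $\rho$. Raising $s_i$ raises her value and so cannot lower this probability. At the all-ones profile, all $d+1$ agents therefore win with probability at least $\rho$.
\end{remark}

\section{Polymatroid Auction for Single-Parameter Agents}\label{sec:poly}

For a general polymatroid, the leader is replaced by the greedy allocation. Section~\ref{sec:greedy} collects the facts about it that we need. Section~\ref{sec:sampling} compares the common greedy run with the runs that the individual agents see, and bounds its welfare. Section~\ref{sec:final} assembles the mechanism.

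\subsection{Greedy Allocation}\label{sec:greedy}

Write $f(A\mid B)=f(A\cup B)-f(B)$. For a weight vector $w\ge0$, order the elements of positive weight by decreasing weight, breaking ties by index. The \emph{greedy share} $G_e(w)$ of such an element $e$ is $f(e\mid B)$, where $B$ is the set of elements before it. Elements of weight zero get share zero. We write $G_A(w)=\sum_{e\in A}G_e(w)$. A \emph{prefix} is an initial segment of the order.

Edmonds~\cite{Edm70} showed that $G(w)$ lies in $P$ and maximizes $w\cdot x$ over $P$. By telescoping, $G_H(w)=f(H)$ for every prefix $H$. Hence the maximum equals
\begin{equation}\label{eq:layer}
W(w):=w\cdot G(w)=\int_0^\infty f(\{e:w_e\ge t\})\,dt .
\end{equation}

\begin{lemma}\label{lem:greedy}
The greedy shares have the following properties.
\begin{enumerate}
\item[(a)] $G_e(w)$ is non-decreasing in $w_e$ and non-increasing in every other weight.
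\item[(b)] If $H$ is a prefix and $H'\subseteq H$, then $f(A\mid H')-f(A\mid H)\le G_{H\setminus H'}(w)$ for every set $A$.
\item[(c)] Setting the weights of a set $K$ to zero raises the shares outside $K$ by at most $G_K(w)$ in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from submodularity. For (b), monotonicity of $f$ bounds the left side by $f(H)-f(H')$. We have $f(H)=G_H(w)$, and $f(H')\ge G_{H'}(w)$ because $G(w)\in P$. For (c), the sum of all shares is $f$ of the support of the weights, and this does not increase. \qed
\end{proof}

\subsection{Foundations of Random Sampling}\label{sec:sampling}

We call the weight vector $z=(\xi_kv_k)_k$ the \emph{common market}. Allocating $G(z)$ is feasible but not truthful, since $s_i$ affects the weights of the competitors of agent $i$. The \emph{market of agent $i$} is the vector $z^i$ given by
\[
z^i_i=z_i,\qquad z^i_k=\xi_kv_k^{(i)}=(1-\delta_{ki})z_k\quad(k\ne i).
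\]
Let $y_i=\E[G_i(z^i)]$ be her expected share in her own market.

\begin{lemma}\label{lem:mono}
The vector $y$ satisfies
\begin{itemize}
\item agent monotonicity: $y_i\ge\E[G_i(z)]$ for every agent $i$;
\item approximate supply monotonicity: $y(T)\le(1+\kappa d)f(T)$ for every $T\subseteq[n]$.
\end{itemize}
\end{lemma}

\begin{proof}
The first property is Lemma~\ref{lem:greedy}(a).

For the second, fix $T$ and set the weights outside $T$ to zero in all markets. By Lemma~\ref{lem:greedy}(a), this can only raise the shares of the agents in $T$. We may therefore assume that $\sum_kG_k(z)\le f(T)$.

Consider an agent $i$ with $z_i>0$. Let
\[
H=\{k\ne i:z_k>z_i\},\qquad H'=\{k\ne i:(1-\delta_{ki})z_k>z_i\}\subseteq H .
\]
Almost surely $z_i$ is tied with no other weight in $z$ or $z^i$. Then $G_i(z)=f(i\mid H)$ and $G_i(z^i)=f(i\mid H')$. Since $H$ is a prefix for $z$, Lemma~\ref{lem:greedy}(b) gives
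\begin{equation}\label{eq:over}
G_i(z^i)\le G_i(z)+\sum_{k\ne i}G_k(z)\cdot\one\bigl[(1-\delta_{ki})z_k<z_i<z_k\bigr].
\end{equation}
This also holds when $z_i=0$, as the left side is then zero.

Fix $k\ne i$ and all discounts other than $\xi_i$. As long as $z_i<z_k$, agent $i$ does not precede $k$, so $G_k(z)$ equals a number $a$ that does not depend on $\xi_i$. By Lemma~\ref{lem:cross}, the conditional expectation of the $k$-th summand in~\eqref{eq:over} is at most
\[
a\cdot\kappa\delta_{ki}\Pr[z_i<z_k\mid\xi_{-i}]\le\kappa\delta_{ki}\,\E[G_k(z)\mid\xi_{-i}].
\]
(If $z_k=0$, both sides are zero.) Taking expectations in~\eqref{eq:over}, summing over $i$ and using~\eqref{eq:self},
\[
y(T)\le\sum_k\E[G_k(z)]\Bigl(1+\kappa\sum_{i\ne k}\delta_{ki}\Bigr)\le(1+\kappa d)f(T). \tag*{\qed}
\]
\end{proof}

Next we show that the common market has high welfare when it is measured by the undiscounted values.

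\begin{lemma}\label{lem:welfare}
For $\kappa\in[\frac12,1]$, we have $\E\bigl[\sum_iv_iG_i(z)\bigr]\ge\bigl(1-\frac1{4\kappa}\bigr)\opt$.
\end{lemma}

\begin{proof}
Let $x^*\in P$ be an optimal allocation. For $t>0$, put
\[
H_t=\{k:z_k\ge t\},\qquad\mu_i(t)=\min\bigl\{x_i^*,\,f(i\mid H_t\setminus\{i\})\bigr\},
\]
and let $\mu_i(0)=0$. The function $\mu_i$ does not depend on $\xi_i$. Almost surely $G_i(z)\ge\mu_i(z_i)$.

For every set $U$ we have $x^*(U)\le f(U\cup H_t)\le f(H_t)+\sum_{i\in U}f(i\mid H_t)$. Choosing $U=\{i:x_i^*>f(i\mid H_t)\}$ gives
\[
f(H_t)\ge\sum_i\bigl(x_i^*-f(i\mid H_t)\bigr)^+=\sum_i\bigl(x_i^*-\one[z_i<t]\,\mu_i(t)\bigr).
\]
All summands are non-negative, so when we integrate over $t$ we may restrict the $i$-th one to $t\le v_i$. By~\eqref{eq:layer}, almost surely
\begin{align*}
\sum_iv_iG_i(z)&=\int_0^\infty f(H_t)\,dt+\sum_i(v_i-z_i)G_i(z)\\
&\ge\sum_i\Bigl(v_ix_i^*-\int_0^{v_i}\one[z_i<t]\,\mu_i(t)\,dt+(v_i-z_i)\mu_i(z_i)\Bigr).
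\end{align*}

Take an agent with $v_i>0$; the other terms are zero. Fix all discounts except $\xi_i$, and substitute $t=qv_i$. For $q\in(0,1)$, we have $\Pr[z_i<qv_i]=1-\kappa+\kappa q$, and $\xi_i$ has density $\kappa$ at $q$. The conditional expectation of the $i$-th term is therefore
\[
v_i\Bigl(x_i^*-\int_0^1\bigl((1-\kappa+\kappa q)-\kappa(1-q)\bigr)\mu_i(qv_i)\,dq\Bigr).
\]
Since $0\le\mu_i\le x_i^*$ and $\kappa\ge\frac12$, the integral is at most
\[
x_i^*\int_0^1\bigl(1-2\kappa(1-q)\bigr)^+dq=\frac{x_i^*}{4\kappa}.
\]
Summing over the agents proves the lemma. \qed
\end{proof}

\subsection{Final Mechanism}\label{sec:final}

Algorithm~\ref{alg:poly} gives each agent her expected share in her own market, clipped by the factor from Lemma~\ref{lem:mono}.

\begin{algorithm}[tb]
\caption{\; Polymatroid Auction for Single-Parameter Agents}\label{alg:poly}
\begin{algorithmic}[1]
\Require The reported signals and value functions, and the rate $\kappa$ from~\eqref{eq:kappa}.
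\Ensure An allocation $x\in P$ and expected payments.
\For{each agent $i$}
\State For discounts $\xi$, let $g_i(t)$ be her greedy share when her weight is $\xi_it$ and each $k\ne i$ has weight $\xi_kv_k^{(i)}$.
\State Let $\pi_i=v_ig_i(v_i)-\int_0^{v_i}g_i(t)\,dt$.
\State $x_i\gets\E[g_i(v_i)]/(1+\kappa d)$ and $p_i\gets\E[\pi_i]/(1+\kappa d)$. \Comment{Supply Clipping}
\EndFor
\State \Return $x$ and $p$. For a matroid, serve a random independent set with marginals $x$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every polymatroid and private $d$-self-bounding valuations, Algorithm~\ref{alg:poly} is feasible and truthful, and its approximation ratio is at least $\rho_d$. For private SOS valuations, the ratio is at least $\frac{3-\sqrt5}{2}$.
\end{theorem}

\begin{proof}
We have $g_i(v_i)=G_i(z^i)$, so $x=y/(1+\kappa d)$. Feasibility is the second property in Lemma~\ref{lem:mono}.

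The function $g_i$ depends on the reports only through the shadows. It is non-decreasing by Lemma~\ref{lem:greedy}(a), and $g_i(0)=0$. Consider the menu that offers, for each $t\ge0$, the share $g_i(t)$ at the price $tg_i(t)-\int_0^tg_i(u)\,du$. For an agent with value $v_i$, the option $t=v_i$ is optimal~\cite{Mye81}, and $t=0$ is the empty option. Truthfulness follows from Lemma~\ref{lem:menu}.

Finally, the first property in Lemma~\ref{lem:mono}, Lemma~\ref{lem:welfare} and~\eqref{eq:rho} give
\[
\sum_iv_ix_i\ge\frac{\E\bigl[\sum_iv_iG_i(z)\bigr]}{1+\kappa d}\ge\rho_d\cdot\opt. \tag*{\qed}
\]
\end{proof}

\section{Auctions for Multi-Parameter Agents}\label{sec:multi}

An agent now has several value functions, one for each thing she may receive. Each of them is private and $d$-self-bounding, and they need not be related to one another. We give each agent a single discount for all her values. It acts as a random weight in a VCG auction, which keeps her menu independent of her report. We have not optimized the constants in this section.

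\subsection{Additive Agents Under a Polymatroid Constraint}

The polymatroid is now defined on a ground set $E=E_1\cup\dots\cup E_n$ with disjoint parts. Agent $i$ has a value function $v_e$ for each $e\in E_i$, and her value for $x\in P$ is $\sum_{e\in E_i}v_ex_e$. For example, additive agents may bid on heterogeneous items when the set of sold items must be independent in a matroid. Then $E$ is the set of agent--item pairs, and $f(A)$ is the rank of the items that occur in $A$.

For $e\notin E_i$, write $v_e^{(i)}=(1-\delta_{ei})v_e$. As in~\eqref{eq:self}, the $\delta_{ei}$ sum to at most $d$ over the agents $i$ who do not own $e$. In the common market, an element $e\in E_k$ has weight $z_e=\xi_kv_e$. The market $z^i$ agrees with $z$ on $E_i$ and has $z^i_e=(1-\delta_{ei})z_e$ elsewhere. The mechanism is Algorithm~\ref{alg:additive}.

\begin{algorithm}[tb]
\caption{\; Polymatroid Auction for Additive Agents}\label{alg:additive}
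\begin{algorithmic}[1]
\Require The reported signals and value functions. The sampling rate is $\kappa=1/4$.
\Ensure An allocation $x\in P$ and expected payments.
\For{each agent $i$}
\State For discounts $\xi$, let $W_{-i}=\max_{x'\in P}\sum_{e\notin E_i}z^i_ex'_e$.
\State Let $\pi_i=\bigl(W_{-i}-\sum_{e\notin E_i}z^i_eG_e(z^i)\bigr)/\xi_i$ if $\xi_i>0$, and $\pi_i=0$ otherwise.
\State $x_e\gets\E[G_e(z^i)]/(1+\frac{4d}3)$ for all $e\in E_i$, and $p_i\gets\E[\pi_i]/(1+\frac{4d}3)$. \Comment{Supply Clipping}
\EndFor
\State \Return $x$ and $p$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:additive}
Algorithm~\ref{alg:additive} is feasible and truthful, and its approximation ratio is at least $\frac{3}{15+20d}$.
\end{theorem}

Feasibility rests on the following substitute for~\eqref{eq:over}. It holds for arbitrary numbers $v_e\ge0$ and $\delta_{ei}\in[0,1]$.

\begin{lemma}\label{lem:additive}
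For every agent $i$,
\[
\E\bigl[G_{E_i}(z^i)\bigr]\le\E\bigl[G_{E_i}(z)\bigr]+\frac{4\kappa}{1-\kappa}\sum_{e\notin E_i}\delta_{ei}\,\E[G_e(z)].
\]
\end{lemma}

\begin{proof}
Fix the discounts of the other agents and abbreviate $\delta_e=\delta_{ei}$. Split the elements outside $E_i$ into $K=\{e:\delta_e>\frac12\}$ and $L=\{e:\delta_e\le\frac12\}$. Let $a$ be the vector of greedy shares for $z$ with $E_i$ set to zero, and let $a'$ be the one with $E_i\cup K$ set to zero. Neither depends on $\xi_i$. Let $\bar z$ and $\bar z^i$ be $z$ and $z^i$ with $K$ set to zero. By Lemma~\ref{lem:greedy}(a) and (c),
\begin{equation}\label{eq:heavy}
G_{E_i}(z^i)\le G_{E_i}(\bar z^i),\qquad G_{E_i}(\bar z)\le G_{E_i}(z)+G_K(z)\le G_{E_i}(z)+a(K).
\end{equation}

We next compare $\bar z^i$ with $\bar z$. List the elements of $E_i$ with positive value as $e_1,e_2,\dots$, by decreasing value and with ties broken by index. Let $O_j=\{e_1,\dots,e_j\}$ and $O_0=\emptyset$. For $t>0$, define
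\[
H(t)=\{e\in L:z_e\ge t\},\qquad H'(t)=\{e\in L:(1-\delta_e)z_e\ge t\},
\]
\[
\Delta_j(t)=f\bigl(e_j\mid O_{j-1}\cup H'(t)\bigr)-f\bigl(e_j\mid O_{j-1}\cup H(t)\bigr)\ge0 .
\]
For almost every $\xi_i\in(0,1]$, the shares of $e_j$ in $\bar z^i$ and $\bar z$ differ by $\Delta_j(\xi_iv_{e_j})$. Moreover,
\[
\int_0^1\Delta_j(\xi v_{e_j})\,d\xi=\frac1{v_{e_j}}\int_0^{v_{e_j}}\Delta_j(t)\,dt\le\int_0^{v_{e_j}}\Delta_j(t)\,\frac{dt}t .
\]
For fixed $t$, let $O(t)=\{e\in E_i:v_e\ge t\}$. The sum of $\Delta_j(t)$ over $e_j\in O(t)$ telescopes to $f(O(t)\mid H'(t))-f(O(t)\mid H(t))$. By Lemma~\ref{lem:greedy}(b), this is at most $a'(H(t)\setminus H'(t))$. An element $e\in L$ belongs to $H(t)\setminus H'(t)$ exactly when $(1-\delta_e)z_e<t\le z_e$. Hence
\[
\int_0^1\bigl(G_{E_i}(\bar z^i)-G_{E_i}(\bar z)\bigr)\,d\xi_i\le\sum_{e\in L}a'_e\ln\frac1{1-\delta_e}\le2\sum_{e\in L}\delta_ea_e+a(K).
\]
The last step uses three facts: $\ln\frac1{1-\delta_e}\le2\delta_e\le1$ on $L$, $a'\ge a$ on $L$, and $a'(L)-a(L)\le a(K)$ by Lemma~\ref{lem:greedy}(c).

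Now add~\eqref{eq:heavy} and use $a(K)\le2\sum_{e\in K}\delta_ea_e$. An unsampled agent gets nothing in either market, so
\[
\E\bigl[G_{E_i}(z^i)-G_{E_i}(z)\mid\xi_{-i}\bigr]\le4\kappa\sum_{e\notin E_i}\delta_ea_e .
\]
Finally, $G_e(z)=a_e$ when $\xi_i=0$, and therefore $(1-\kappa)\E[a_e]\le\E[G_e(z)]$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:additive}]
For feasibility, fix $T\subseteq E$. As in Lemma~\ref{lem:mono}, we may set all weights outside $T$ to zero. Summing Lemma~\ref{lem:additive} over the agents, with $\kappa=\frac14$, bounds the unclipped allocation of $T$ by $(1+\frac{4d}3)f(T)$.

For truthfulness, a sampled agent $i$ is offered the $E_i$-part of every $x'\in P$ at the price $\bigl(W_{-i}-\sum_{e\notin E_i}z^i_ex'_e\bigr)/\xi_i$. This menu contains the empty option. The vector $G(z^i)$ is a best choice for her, because it maximizes $z^i\cdot x'$. So Lemma~\ref{lem:menu} applies.

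For the welfare, Lemma~\ref{lem:greedy}(a) shows that the unclipped allocation has value at least $V=\E\bigl[\sum_ev_eG_e(z)\bigr]$. Note that $V\ge\E[W(z)]$, since $z\le v$. Let $H_t=\{e:z_e\ge t\}$ and $O_i(t)=\{e\in E_i:v_e\ge t\}$. With the other discounts fixed, $W(z)$ is convex in $\xi_i$, and $\sum_{e\in E_i}v_eG_e(z)$ is a subgradient. Integrating over $\xi_i$ and using~\eqref{eq:layer},
\[
\E\Bigl[\sum_{e\in E_i}v_eG_e(z)\Bigr]=\kappa\,\E\int_0^\infty f\bigl(O_i(t)\mid H_t\setminus E_i\bigr)\,dt\ge\kappa\,\E\int_0^\infty f\bigl(O_i(t)\mid H_t\bigr)\,dt .
\]
By submodularity and monotonicity, $\sum_if(O_i(t)\mid H_t)\ge f(\{e:v_e\ge t\})-f(H_t)$. Thus
\[
V\ge\kappa\bigl(\opt-\E[W(z)]\bigr)\ge\kappa(\opt-V),
\]
which gives $V\ge\opt/5$. Dividing by $1+\frac{4d}3$ yields the stated ratio. \qed
\end{proof}

\subsection{Multi-Unit Auction with Arbitrary Values}

There are $m$ identical units. Agent $i$ has a value function $v_{iq}$ for each quantity $q\in\{1,\dots,m\}$, and $v_{i0}=0$. We assume nothing about how the value varies with $q$. In particular, the setting includes knapsack auctions, whose constraint is not a matroid.

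Here the greedy run is replaced by a single price per unit. Define
\[
\lambda=\max_{q\in\{0,\dots,m\}^n}\frac{\sum_kv_{kq_k}}{m+\sum_kq_k}.
\]
Let $\lambda_i\le\lambda$ be the same quantity in the market of agent $i$, that is, computed from the shadows $v^{(i)}_{kq}$ of the agents $k\ne i$. Let $D_i(p)$ be the smallest $q$ that maximizes $v_{iq}-pq$, and let $u_i(p)$ be this maximum. In this subsection $\kappa=1$, so every discount is uniform on $(0,1]$. The mechanism is Algorithm~\ref{alg:units}.

\begin{algorithm}[tb]
\caption{\; Multi-Unit Auction with Arbitrary Values}\label{alg:units}
\begin{algorithmic}[1]
\Require The reported signals and value functions.
\Ensure A random allocation of the $m$ units and expected payments.
\For{each agent $i$}
\State Let $Q_i=D_i(\lambda_i/\xi_i)$ be her demand at the random unit price $\lambda_i/\xi_i$.
\State $x_{iq}\gets\Pr[Q_i=q]/(2d+4)$ for $q\ge1$, and $p_i\gets\E[Q_i\lambda_i/\xi_i]/(2d+4)$. \Comment{Supply Clipping}
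\EndFor
\State \Return $p$ and a random feasible allocation that gives agent $i$ exactly $q\ge1$ units with probability $x_{iq}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:units}
Algorithm~\ref{alg:units} is feasible and truthful, and its approximation ratio is at least $\frac1{4d+8}$.
\end{theorem}

\begin{proof}
Assume $\lambda>0$, as otherwise nothing is demanded and $\opt=0$. By definition, $\sum_k(v_{kq_k}-\lambda q_k)\le m\lambda$ for every vector $q$, with equality at a maximizer $q^*$. An optimal allocation uses at most $m$ units, so $\lambda\ge\opt/(2m)$. Thus
\begin{equation}\label{eq:util}
\sum_iu_i(\lambda)=m\lambda\ge\opt/2 .
\end{equation}

We first bound the expected demand. Using $q^*$ without agent $i$ in the definition of $\lambda_i$ gives
\[
\lambda-\lambda_i\le\frac{v_{iq_i^*}+\sum_{k\ne i}\bigl(v_{kq_k^*}-v^{(i)}_{kq_k^*}\bigr)}{m+\sum_kq_k^*}.
\]
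By the self-bounding property, $\sum_i(\lambda-\lambda_i)\le(1+d)\lambda$. The price of agent $i$ is below $\lambda$ with probability $1-\lambda_i/\lambda$. At any $p\ge\lambda$ its density is $\lambda_i/p^2\le1/\lambda$. Since $\int_\lambda^\infty D_i(p)\,dp=u_i(\lambda)$,
\[
\sum_i\E[Q_i]\le\sum_i\Bigl(m\Bigl(1-\frac{\lambda_i}\lambda\Bigr)+\frac{u_i(\lambda)}\lambda\Bigr)\le(d+2)m .
\]
Consequently $2x$ lies in the polytope
\[
\mathcal L=\Bigl\{x'\ge0:\ \sum_{q\ge1}x'_{iq}\le1\ \ \forall i,\quad\sum_{i,q}q\,x'_{iq}\le m\Bigr\}.
\]

We now show that the lottery in the last step exists, by the argument of~\cite{LS11}. Add a slack variable $x'_{i0}$ for each agent. A vertex of $\mathcal L$ then has at most $n+1$ non-zero variables, so at most one agent is fractional. The integral agents form a feasible allocation, and so does any one quantity for the fractional agent. Hence, for non-negative weights, the maximum over $\mathcal L$ is at most twice the maximum over feasible allocations. The convex hull of the feasible allocations is downward closed, so by separation it contains $\frac12\mathcal L$. In particular it contains $x$, which proves feasibility.

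Truthfulness follows from Lemma~\ref{lem:menu}, since agent $i$ buys her demand at a price computed from the shadows.

For the welfare, consider the convex function $\psi(\xi)=\max_q(\xi v_{iq}-\lambda_iq)$. At $\xi=\xi_i$, the value $v_{iQ_i}$ is a subgradient. Therefore
\[
\E[v_{iQ_i}]=\psi(1)-\psi(0)=u_i(\lambda_i)\ge u_i(\lambda).
\]
By~\eqref{eq:util}, the expected welfare is at least $\frac{\opt/2}{2d+4}$. \qed
\end{proof}

\section{Conclusion and Open Problems}

Private SOS valuations admit a truthful constant approximation under every matroid and polymatroid constraint, and in two multi-parameter environments. The proofs compare a sampled market with the copies of it in which one signal is erased.

Two questions remain. First, we have not determined the optimal ratio, which for SOS valuations lies between $\frac{3-\sqrt5}{2}$ and $\frac12$. Second, our argument uses the fact that lowering the competitors' values never hurts an agent in the greedy run. This fails for matchings and for general downward-closed constraints. We do not know whether a constant ratio is possible there with private valuations.

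\appendix

\section{Polynomial-Time Implementation for Matroids}\label{app:time}

Algorithm~\ref{alg:poly} is defined through exact expectations. Estimating them by sampling would leave a small probability of an infeasible allocation, and discarding that event would spoil truthfulness. We repair this bias exactly.

We work with unit-cost real arithmetic, a rank oracle, and oracles for values and shadows. For SOS valuations, a shadow is a single value query. We use two known tools.
\begin{itemize}
\item Membership in a matroid polytope can be tested, and a member decomposed into independent sets, in polynomial time~\cite{Cun84}.
\item Given $c>0$ and a coin of unknown bias $\beta$ with $c\beta\le\frac12$, a coin of bias exactly $c\beta$ can be simulated with $O(1+c)$ flips in expectation~\cite{Hub16}.
\end{itemize}

\begin{theorem}\label{thm:time}
For every matroid and $\epsilon\in(0,\frac12)$, there is a feasible and truthful mechanism with approximation ratio at least $(1-2\epsilon)\rho_d$ whose expected running time is polynomial in $n$ and $1/\epsilon$. A truthful agent never pays more than the value she receives.
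\end{theorem}

\begin{proof}
Let $C=1+\kappa d+\epsilon$. Draw $N=\lceil\frac{n^2}{2\epsilon^2}\ln\frac{2n^2}{\epsilon}\rceil$ independent discount vectors, and let $\hat y_i$ be the average of $G_i(z^i)\in\{0,1\}$ over them. Call $\hat y$ \emph{bad} if $\hat y/C\notin P$.

Suppose that $\hat y_i\le y_i+\epsilon/n$ for all $i$. If $f(T)=0$, then $\hat y(T)=0$. If $f(T)\ge1$, then $\hat y(T)\le Cf(T)$ by Lemma~\ref{lem:mono}. So $\hat y$ is not bad, and Hoeffding's inequality gives $\Pr[\hat y\text{ is bad}]\le\frac{\epsilon}{2n}$. Define
\[
\beta_i=\E\bigl[\hat y_i\cdot\one[\hat y\text{ is bad}]\bigr]\le\frac\epsilon{2n}.
\]
A coin of bias $\beta_i$ can be flipped in polynomial time by drawing a fresh $\hat y$.

The mechanism has two branches. With probability $1-\epsilon$, it draws $\hat y$. It serves nobody if $\hat y$ is bad, and otherwise serves a random independent set with marginals $\hat y/C$. With probability $\epsilon$, it picks a uniformly random agent $i$ and serves her alone with probability $\frac{n(1-\epsilon)}{\epsilon C}\beta_i\le\frac12$, using the simulated coin. A loop has $\beta_i=0$, so both branches are feasible. Agent $i$ is served with probability exactly
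\[
\frac{1-\epsilon}C(y_i-\beta_i)+\frac{1-\epsilon}C\beta_i=\frac{1-\epsilon}C\,y_i .
\]

If $i$ is served, the mechanism redraws the discounts until $G_i(z^i)=1$ and charges her the corresponding $\pi_i$ from Algorithm~\ref{alg:poly}. This is the threshold at which $g_i$ jumps to one, so it is at most $v_i$ and is found by one greedy run. Since $\pi_i=0$ whenever $G_i(z^i)=0$, her expected payment is $\frac{1-\epsilon}C\E[\pi_i]$. If $y_i>0$, the expected number of redraws for her is $\Pr[i\text{ is served}]/y_i\le1$.

Thus all expected allocations and payments are those of Algorithm~\ref{alg:poly}, multiplied by the constant $(1-\epsilon)(1+\kappa d)/C\ge1-2\epsilon$. Truthfulness and the ratio follow from Theorem~\ref{thm:main}. \qed
\end{proof}

\end{document}
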